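\documentclass{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,slashed}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\Sy}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\Lie}{\mathcal L}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Imm}{\operatorname{Im}}
\newcommand{\fb}{\mathfrak b}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sG}{\mathsf G}
\newcommand{\sR}{\mathsf R}
\newcommand{\sv}{\mathsf v}
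\newcommand{\sn}{\slashed\nabla}
\newcommand{\eps}{\epsilon}
\newcommand{\glin}{g_{\rm lin}}
\newcommand{\gapp}{g_{\rm app}}

\title{Scattering solutions of the Einstein vacuum equations\\ with several black holes on hyperbolic orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct smooth, asymptotically flat solutions of the Einstein vacuum equations in $3+1$ dimensions which describe any finite number of black holes coming in from the infinite past. The masses, the distinct velocities and the impact parameters are arbitrary. The solutions have the following properties: i) as $t\to-\infty$, each black hole converges to a Schwarzschild black hole, smoothly across its future horizon; ii) there is no incoming radiation. For large impact parameters they extend through the closest approach. The proof has two parts: 1) constructing a solution to infinite order; 2) correcting it with a linear estimate that loses no derivatives and is uniform over infinite time. The estimate relies on a gauge in which the first order terms of the linearised equations are antisymmetric at the photon sphere.
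\end{abstract}

\section{Introduction}

The subject of this paper is the scattering problem for the Einstein vacuum equations
\begin{equation}\label{eve}
\Ric(g)=0
\end{equation}
in $3+1$ dimensions, for an asymptotic state made of several black holes in relative motion. Angelopoulos and Kadar \cite{AK} studied a model of this problem: a semilinear scalar wave equation on a fixed multi-black hole background, which does not solve the field equations. We treat \eqref{eve} itself.

\begin{theorem}[Rough version]\label{rough}
Choose masses $m_1,\dots,m_n>0$ and $n$ timelike lines in Minkowski space with pairwise distinct velocities. There is a smooth, asymptotically flat solution of \eqref{eve}, defined for all sufficiently negative times, which contains $n$ black holes and no incoming radiation. As $t\to-\infty$, the $j$-th black hole follows the $j$-th line, up to the logarithmic drift caused by the others. It converges to the Schwarzschild solution of mass $m_j$ in a region extending across the future horizon.
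\end{theorem}

There is no symmetry assumption, and neither the velocities nor the mass ratios need to be small.

\paragraph{Overview:} Section~\ref{s:mot} discusses earlier work, Section~\ref{s:res} gives the precise statements, and Section~\ref{s:ideas} describes the proof.

\subsection{Motivation}\label{s:mot}

\subsubsection{Spacetimes with several black holes}

Configurations of black holes on hyperbolic orbits are the expected asymptotic states of \eqref{eve}. Towards the future they appear in the final state conjecture, and their construction is the problem posed in \cite[\S1.1.2]{AK}. Towards the past, with no incoming radiation, they are the starting point of post-Minkowskian scattering theory \cite{Da} and of the arguments against a smooth null infinity \cite{Ke}. To our knowledge, no solution of \eqref{eve} with such asymptotics and $n\ge2$ has been constructed in either time direction.

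Initial data with many black holes are known \cite{CCI}, and a part of the evolution of some such data is controlled in \cite{CM}. Global multi-black hole solutions exist with charge (the Majumdar--Papapetrou family) or with a positive cosmological constant \cite{KT,H2}. The Kerr stability theorems \cite{H4,Sz} concern a single black hole.

The closest result is due to Hintz \cite{H3}, who glues a Kerr black hole of small mass along a timelike geodesic of a given vacuum spacetime. His theorem allows spin and a general background, but it holds on compact subsets of that background. It therefore does not reach timelike infinity, where scattering data are posed.

\subsubsection{The direction of time}

The interaction of the black holes decays only polynomially. If the scattering data are placed in the future, one solves backwards along the event horizons and meets the blue-shift. For this reason Dafermos, Holzegel and Rodnianski \cite{DHR} assume exponential decay, and they conjecture that generic polynomially decaying data produce a singular horizon. The same effect leads Angelopoulos and Kadar to extremal black holes.

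We place the data in the past, so that the red-shift has a favourable sign. Three difficulties remain. The linearised equations have solutions that grow in time, which describe the motion of the holes. They form a system without an evident positive energy, on a background with trapping. Finally, the estimates must be uniform over infinitely many dyadic time scales.

\subsection{Main results}\label{s:res}

Fix $m_1,\dots,m_n>0$ and $\theta\in(0,1)$. In Minkowski space $(\R^{1+3}_{t,x},\eta)$, we call the lines $z_j(t)=b_j+t\sv_j$ \emph{$\lambda$-separated} if
\begin{equation}\label{sep}
|\sv_j|\le1-\theta,\qquad |z_j(t)|\le |t|/\theta,\qquad |z_i(t)-z_j(t)|\ge\theta|t|\qquad(i\ne j,\ t\le-\lambda/2).
\end{equation}
Let $(t_j,y_j)$ be the rest frame of the $j$-th line with origin $(0,b_j)$, and put
\[
r_j=|y_j|,\qquad r=\min_j r_j,\qquad \rho=(t^2+|x|^2)^{1/2}.
\]
Let $g_j=\eta+e_j$ be the Schwarzschild metric of mass $m_j$ in the coordinates $(t_j,y_j)$, written in a form regular at the future horizon $r_j=2m_j$. We work on
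\[
\M=\{\tau\le-\lambda\}\cap\{r_j\ge m_j\text{ for all }j\},
\]
where $\tau$ is a time function with $|\tau-t|\le|t|/4$. The first order deflection $\zeta_j$ of the $j$-th line is given by the linearised geodesic equation in the field of the other holes:
\begin{equation}\label{geod}
\frac{d^2\zeta_j^\mu}{dt_j^2}=-\Gamma^\mu_{00}\Big[\sum_{i\ne j}e_i\Big](t_j,0),\qquad \frac{d\zeta_j}{dt_j}\to0\ \text{ as }t_j\to-\infty .
\end{equation}
Here $\Gamma$ is the linearised Christoffel symbol. We extend the $\zeta_j$ to an explicit vector field $\xi=O(\log\rho)$, supported in narrow cones around the lines. The objects $g_j,\tau,\xi$ are defined in Section~\ref{s:pre}.

\begin{theorem}[Black holes on hyperbolic orbits]\label{main}
There is $\lambda_0=\lambda_0(m_1,\dots,m_n,\theta)$ such that, for every $\lambda\ge\lambda_0$ and all $\lambda$-separated lines, there is a smooth Lorentzian metric $g$ on $\M$ with $\Ric(g)=0$ and
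\begin{equation}\label{form}
g=\eta+\sum_je_j+\Lie_\xi\eta+h,\qquad |h|\le C\rho^{-2}r^{1/3}.
\end{equation}
The bound holds with all conormal derivatives, that is, $h\in\A^{5/3,2}$ in the notation of Section~\ref{s:spaces}. The constants do not depend on $\lambda$ or on the lines. Moreover:
\begin{enumerate}
\item[i)] In a cone $r_j\le 2\delta|t_j|$, with $\delta=\delta(\theta)>0$, we have $g-g_j=O(r_jt^{-2})$. The spheres $\{r_j=3m_j/2,\ t_j={\rm const}\}$ are future trapped.
\item[ii)] The level sets of $\tau$ are spacelike and asymptotically flat.
\item[iii)] The curvature is $O(r^{-3})$ on all of $\M$. In particular, it has no $1/r$ term at past null infinity: there is no incoming radiation.
\end{enumerate}
\end{theorem}

The term $\Lie_\xi\eta$ appears because our coordinates keep the black holes on the straight lines. The change of coordinates ${\rm id}+\xi$ removes it to leading order and places the black holes on the lines displaced by $\zeta_j$.

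Any lines with distinct velocities satisfy \eqref{sep} for some $\theta$ and all large $\lambda$, so Theorem~\ref{rough} follows. The uniformity in Theorem~\ref{main} gives more.

\begin{cor}[A scattering event]\label{flyby}
Fix pairwise disjoint timelike lines with distinct velocities, and a time $T\in\R$. For all small $\eps>0$ there is a solution as in Theorem~\ref{rough}, with masses $\eps m_j$, which exists for $-\infty<t\le T$.
\end{cor}

\begin{proof}
Translate time so that $T=-2$. The lines are then $1$-separated for some $\theta$. Dilate by $\lambda=1/\eps$ and apply Theorem~\ref{main}, noting that $t\le-2\lambda$ implies $\tau\le-\lambda$.
\end{proof}

The time $T$ may lie after all the closest approaches. Reversing time in Theorem~\ref{main} gives the receding configuration.

\begin{cor}[Receding holes]\label{receding}
For any masses and any timelike lines with distinct velocities, there is a smooth asymptotically flat vacuum spacetime, defined for all large $t$ and free of outgoing radiation, which converges along the $j$-th line to the Schwarzschild exterior of mass $m_j$ as $t\to+\infty$, locally uniformly in $r_j>2m_j$.
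\end{cor}

\begin{remark}[What is not proved]
In Corollary~\ref{receding} the smooth horizons are the past ones. The future horizons lie on the boundary of the spacetime, and we claim no regularity there; the conjecture of \cite{DHR} suggests that they are singular. Receding black holes with smooth future horizons are not constructed here. Nor do we treat non-zero asymptotic spins.
\end{remark}

\subsection{Ideas of the proof}\label{s:ideas}

As in \cite{AK,H3}, we first find an approximate solution and then correct it. Beyond standard elliptic and hyperbolic theory we use two published results, stated in Section~\ref{s:known}. These are the description of the Schwarzschild resolvent by H\"afner, Hintz and Vasy \cite{HHV}, and local energy decay near Minkowski space \cite{MT}.

\paragraph{Construction of an approximate solution.}
We alternate between the stationary linearised equations on each black hole and the linearised equations on Minkowski space. This is the method of matched asymptotic expansions, made rigorous for small black holes in \cite{H3}. We use coordinates that follow the holes, so that only the mass and the angular momentum have to be modulated.

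\paragraph{A gauge adapted to the photon sphere.}
In harmonic gauge, the transport of polarisations along trapped geodesics has Jordan blocks, which Hintz \cite{H1} handles with pseudodifferential inner products. We remove the Jordan blocks instead. An explicit change of the gauge condition and of the constraint damping terms turns the linearised operator, near the photon sphere, into the wave operator of a connection that preserves a positive definite metric. We make this change only on large angular momenta. On the remaining modes the results of \cite{HHV} apply unchanged.

\paragraph{Weighted energy estimate.}
We commute many times with a timelike vector field that combines the red-shift and the Morawetz vector fields. This extends the red-shift commutation of Dafermos and Rodnianski \cite{DR} to the whole exterior, and it absorbs the first order terms away from the photon sphere. The remaining low order term is controlled by the resolvent, a strategy also used in \cite{H3}. For the weight $|t|^N$ we arrive at an estimate of the form
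\[
N^2\big\||t|^{N-2}u\big\|_{H^{k+1}}\le C_k\big\||t|^NLu\big\|_{H^k},
\]
with $C_k$ independent of $N$. For large $N$ it absorbs the influence of the other holes. Since it gains a derivative, a bootstrap argument handles the quasilinear terms.

\paragraph{Overview:} Section~\ref{s:pre} sets up the geometry and Section~\ref{s:model} the model operators. Section~\ref{s:cur} contains the multiplier estimates, Section~\ref{s:ans} the approximate solution, and Section~\ref{s:lin} the linear estimate for one black hole. Theorem~\ref{main} is proved in Section~\ref{s:multi}.

\section{Geometric and analytic prerequisites}\label{s:pre}

Tensors are measured by their Cartesian components, and $\partial$ denotes all Cartesian spacetime derivatives. Constants may depend on the masses, on $\theta$ and on the number of derivatives, but not on $\lambda$ or on the lines. We write
\[
\sG_gh=h-\tfrac12g\operatorname{tr}_gh,\qquad \fb_g=\dv_g\sG_g,\qquad (\delta_g^*\omega)_{\mu\nu}=\nabla_{(\mu}\omega_{\nu)},
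\]
and $\Ric'_g$ for the linearisation of $\Ric$ at $g$. The Bianchi identity reads $\fb_g\Ric(g)=0$.

\subsection{Spacetimes}

The Schwarzschild metric of mass $m$ is
\[
-D\,dv^2+2\,dv\,dr+r^2\slashed g,\qquad D=1-2m/r,\qquad r\ge m .
\]
Put $t=v-F_0(r)$, where $F_0'>0$ and $DF_0'<2$ everywhere, and $F_0'=1/D$ for $r\ge9m/4$. Then $dt$ is timelike, and $t$ is the static time for $r\ge9m/4$. We use the coordinates $(t,y=r\omega)$, in which the volume form is $dt\,dy$. The metric $g_j$ is this metric for $m=m_j$, written in the coordinates $(t_j,y_j)$. The boundary $r=m$ is spacelike and carries no boundary condition for forward problems. Elements of $C_c^\infty$ need not vanish there.

Put $s_j=r_j/|t_j|$. By \eqref{sep}, the cones $\{s_j\le\theta/5\}$ are disjoint in $\{t\le-\lambda/2\}$. With $c_j=(1-|\sv_j|^2)^{-1/2}$ we have $t=c_j(t_j+\sv_j\cdot y_j)$. Following \cite[\S8]{AK}, we set
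\[
\tau=t-\sum_j\vartheta(s_j)\,c_j\sv_j\cdot y_j .
\]
Here $0\le\vartheta\le1$ vanishes for $s\ge\theta/5$, satisfies $|s\vartheta'|\le\theta/4$, and equals $1$ for $s\le3\delta$. Such a function exists if $\delta=\delta(\theta)$ is small. In the $j$-th cone,
\[
c_j^{-1}d\tau=dt_j+(1-\vartheta)\sv_j\cdot dy_j-\vartheta'(s_j)(\sv_j\cdot y_j)\,ds_j ,
\]
so $d\tau$ is uniformly timelike for $\eta$. Hence $\Omega=\{\tau\le-\lambda\}$ contains the Minkowskian past of each of its points. Note that $\tau=c_jt_j$ for $s_j\le3\delta$.

Let $\cC_j=\Omega\cap\{s_j\le2\delta\}$. We fix two cutoffs depending on $s_j$. The first, $\bar\chi_j$, equals $1$ on $\cC_j$ and is supported in $s_j\le3\delta$. The second, $\chi_j$, equals $1$ for $s_j\le\delta/2$ and is supported in $s_j\le\delta$. On $\cC_j$ we have $\rho\sim|t_j|$ and $r\sim r_j$. Where all $s_j\ge\delta/2$, we have $r\sim\rho$.

\subsection{Function spaces}\label{s:spaces}

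We write $h\in\A^{a,b}$ if $h$ is smooth on $\M$ and
\[
|\partial_{t_j}^i\partial_{y_j}^\alpha h|\lesssim\rho^{-b-i}r_j^{\,b-a-|\alpha|}\ \text{ in }\cC_j,\qquad
|\partial^\alpha h|\lesssim\rho^{-a-|\alpha|}\ \text{ where all }s_j\ge\delta/2 .
\]
Thus $a$ is the decay rate far from the holes and $b$ is the decay rate at bounded distance from them. The spaces shrink as $a$ or $b$ grows, and the indices add under products. We have $\partial:\A^{a,b}\to\A^{a+1,b}$, and $\partial_{t_j}:\A^{a,b}\to\A^{a+1,b+1}$ in $\cC_j$.

On Schwarzschild, $\Sy^\nu$ denotes the stationary tensors with $|\partial^\alpha f|\lesssim r^{\nu-|\alpha|}$. Rotations act on tensors, and $\ell\in\mathbb N_0$ labels the isotypic components of this action. We use the classical fact that, for $\nu\notin\mathbb Z$, the Laplacian on $\R^3\setminus\{0\}$ is an isomorphism from the functions with $|\partial^\alpha u|\lesssim r^{\nu-|\alpha|}$ for all $\alpha$ and all $r>0$ onto the same space of order $\nu-2$.

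\paragraph{Energy spaces.}
A \emph{weight} on Schwarzschild is a function $w(t)>0$ whose rate $\gamma=-w'/w$ satisfies
\[
0<\gamma\le C_0,\qquad |\gamma^{(i)}|\le C_i\gamma^{i+1}\quad(i\ge1).
\]
It is \emph{regular} if also $0\le\gamma'\le\gamma^2/8$. Constants in our estimates depend on $w$ only through the $C_i$. We put
\[
\|u\|_k=\sum_{|\alpha|\le k}\|w\,\partial^\alpha u\|_{L^2(dt\,dy)},\qquad \kappa=\frac{\gamma r}{1+\gamma r}.
\]
Note that $\gamma\lesssim\kappa\le\min(1,\gamma r)$. Powers of $\gamma$, $\kappa$ and $r$ can be moved through the derivatives in these norms. Integration by parts in $t$ gives Hardy's inequality
\begin{equation}\label{hardy}
\|\gamma^{1/2}u\|_0\le\|\gamma^{-1/2}\partial_tu\|_0 .
\end{equation}
If $w$ is regular and $0\le c\le2$, then $w\gamma^c$ is a weight with rate between $3\gamma/4$ and $\gamma$.

We state estimates for $u\in C_c^\infty$. A forward solution with a compactly supported source grows at most exponentially if the operator is stationary at late times. By density, the estimates apply to such a solution whenever $\gamma$ is eventually a large constant.

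\subsection{Orbits}

\begin{lemma}[Comoving coordinates]\label{fermi}
Let $a\ge1$, and let $e$ be a smooth symmetric $2$-tensor on $\cC_j$, including the axis, with $|\partial^\alpha e|\lesssim\rho^{-a-|\alpha|}$. There is a vector field $\xi_j[e]$, supported in $s_j\le3\delta$, such that
\[
e+\Lie_{\xi_j[e]}\eta\in\A^{a,a+2}\ \text{ in }\cC_j,\qquad|\partial^\alpha\xi_j[e]|\lesssim\rho^{1-a-|\alpha|},
\]
with an additional factor $\log\rho$ in the last bound when $a=1$.
\end{lemma}

\begin{proof}
Work in the coordinates $(t_j,y_j)$, and evaluate $\Gamma_{\mu\alpha\beta}=\frac12(\partial_\alpha e_{\mu\beta}+\partial_\beta e_{\mu\alpha}-\partial_\mu e_{\alpha\beta})$ on the axis. Set
\[
\xi_j[e]_\mu=\bar\chi_j\big(\zeta_\mu+\zeta_{\mu i}y^i-\tfrac12\Gamma_{\mu il}y^iy^l\big),\qquad \ddot\zeta_\mu=-\Gamma_{\mu00},\quad\dot\zeta_{\mu i}=-\Gamma_{\mu0i}.
\]
All integrals start at $-\infty$, except that for $a=1$ we take $\zeta_\mu=0$ at $\tau=-\lambda$. The bounds on $\xi_j[e]$ follow. The linearised Christoffel symbols of $e+\Lie_{\xi_j[e]}\eta$ vanish on the axis, hence so do its first derivatives. It is therefore constant along the axis, and it tends to zero at $-\infty$. Thus it vanishes there to second order. In $\cC_j$ it does not involve the undifferentiated $\zeta_\mu$, so Taylor's theorem gives the claim.
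\end{proof}

We define
\[
\xi=\sum_j\xi_j\Big[\sum_{i\ne j}e_i\Big],\qquad\glin=\eta+\sum_je_j+\Lie_\xi\eta .
\]
On the $j$-th line, $\xi$ solves \eqref{geod}. Any other constants of integration of size $O(\log\lambda)$ would serve equally well. For fixed lines one can therefore arrange that $\zeta_j$ is a constant multiple of $\log|t|$ up to $o(1)$.

We call $g$ \emph{adapted} if $g-\glin\in\A^{5/3,2}$. By Lemma~\ref{fermi}, an adapted metric satisfies
\begin{equation}\label{adapted}
g-\eta\in\A^{1/2,0},\qquad g-g_j\in\A^{1,2}\ \text{ in }\cC_j .
\end{equation}
For large $\lambda$ it is Lorentzian, $d\tau$ is uniformly timelike, and the boundaries $r_j=m_j$ are spacelike.

\section{The model operators}\label{s:model}

In this section $g$ is a Schwarzschild metric. Let $\sA$ be a zeroth order operator from $1$-forms to symmetric $2$-tensors, and let $\sB$ be one in the opposite direction. The linearised gauge-fixed Einstein operator and the constraint propagation operator are
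\[
L_{\sA,\sB}=-2\Ric'+2(\delta^*+\sA)(\fb+\sB),\qquad P_\sA=2\fb(\delta^*+\sA).
\]
Here $\sB$ changes the gauge condition and $\sA$ is a constraint damping term \cite{GCHM}. For $\sA=\sB=0$, both operators equal $\nabla^\mu\nabla_\mu$ up to a curvature term. For a stationary operator $L$ we write $\hat L(\sigma)=e^{i\sigma t}Le^{-i\sigma t}$, acting on functions of $y$.

\subsection{Known results}\label{s:known}

\begin{theorem}[H\"afner--Hintz--Vasy \cite{HHV}]\label{hhv}
There is a real, stationary, spherically symmetric bundle map $E$ with compact spatial support such that $L^\sharp=L_{E,0}$ and $P^\sharp=P_E$ have the following properties.
\begin{enumerate}
\item[a)] $\hat P^\sharp(0)$ is injective on $\Sy^{-1/2}$. On tensors with $\ell\ge2$, the operator $\hat L^\sharp(0)$ has a continuous right inverse $\Sy^{-8/3}\to\Sy^{-1/2}$.
\item[b)] Let $L\in\{L^\sharp,P^\sharp\}$. For some $s$, the operator $\hat L(\sigma)$ has a right inverse $\sR(\sigma):H^s_{\rm comp}\to H^2$ which is holomorphic in $\Imm\sigma>0$. As a map $H^s_{\rm comp}\to H^2_{\rm loc}$, and for bounded $\Imm\sigma>0$, it is $O(|\sigma|^s)$ when $|\sigma|\ge1$, while
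\begin{equation}\label{pole}
\sR(\sigma)=\sigma^{-2}\sum_i\phi_i\langle\,\cdot\,,\phi_i^*\rangle+O(|\sigma|^{-1})\qquad\text{when }|\sigma|\le1 .
\end{equation}
The sum is finite, and it is empty for $P^\sharp$. For large $r$, the $\phi_i$ and $\phi_i^*$ are symbols of order $-7/4$ with $\hat L(0)\phi_i=0$ and $\hat L(0)^*\phi_i^*=0$.
\end{enumerate}
\end{theorem}

This is a weak form of the Schwarzschild case of \cite{HHV}. The Fredholm property and the high energy estimates are in \S4 there, the zero modes in \S9, the choice of $E$ and the invertibility of $\hat P^\sharp(\sigma)$ for $\Imm\sigma\ge0$ in \S10, and the resolvent with its double pole in \S11. That paper takes the Fourier transform in a retarded time. Passing to $t$ conjugates the resolvent by $e^{i\sigma r_*}$ near infinity. This makes $\sR(\sigma)f$ decay exponentially, and it does not change the leading Laurent coefficient.

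That coefficient maps into the kernel of $\hat L^\sharp(0)$ and annihilates the range. The kernel is $7$-dimensional. It comes from changes of spin, from asymptotic translations and from one spherically symmetric gauge mode. The cokernel is spanned by the seven tensors $\sG\delta^*\omega^*$, where $\hat P^\sharp(0)^*\omega^*=0$ and $\omega^*$ differs by $O(r^{-1+})$ from a spacetime translation or a rotation. All of these tensors have $\ell\le1$ and are $O(r^{-2+})$.

All our operators $L$ coincide for large $r$ with those for $\sA=\sB=0$. For large $R$, let $\tilde L$ be an operator on $\R^{1+3}$ that interpolates, by a cutoff in $r/R$, between $\Box_\eta$ for $r\le R/8$ and $L$ for $r\ge R/4$.

\begin{lemma}[Far region]\label{far}
Fix $R$ large. For every weight, and $\tilde Lu=f_1+f_2$,
\begin{equation}\label{led}
\|\gamma^{1/2}\partial u\|_0+\|\langle r\rangle^{-3/4}\partial u\|_0+\|\langle r\rangle^{-7/4}u\|_0\lesssim\|\gamma^{-1/2}f_1\|_0+\|\langle r\rangle^{3/4}f_2\|_0 .
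\end{equation}
For $\gamma=\Imm\sigma>0$, the resolvent $\tilde\sR(\sigma):L^2\to H^2$ of $\tilde L$ exists, and in the operator norm of $L^2(\R^3)$,
\begin{equation}\label{res}
\gamma|\sigma|\,\|\tilde\sR\|+\gamma^{1/2}\|\langle r\rangle^{-7/4}\tilde\sR\|+\gamma^{1/2}\|\tilde\sR\langle r\rangle^{-7/4}\|\lesssim1 .
\end{equation}
\end{lemma}

\begin{proof}
Local energy decay holds for small asymptotically flat perturbations of $\Box_\eta$; see \cite{MT} and the statement in \cite[\S1]{MST}. On $\{t\le t'\}$ it implies
\[
\|\partial u\|_{L^\infty L^2}+\|\langle r\rangle^{-3/4}\partial u\|_{L^2}+\|\langle r\rangle^{-7/4}u\|_{L^2}\lesssim\|f_1\|_{L^1L^2}+\|\langle r\rangle^{3/4}f_2\|_{L^2}
\]
for the scalar principal part of $\tilde L$. The matrix terms $O(r^{-2})\partial+O(r^{-3})$ can be put into $f_2$ and absorbed, since they gain a factor $R^{-1/2}$. Square the estimate, integrate it against $-d(w^2)(t')$, and apply \eqref{hardy} to $\int_{-\infty}^{t'}\|f_1\|_{L^2}\,dt$. This gives \eqref{led}.

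The time-reversed adjoint of $\tilde L$ has the same form. For $w=e^{-\gamma t}$, Plancherel's theorem thus gives a priori estimates for the elliptic operator $\hat{\tilde L}(\sigma)$ and for its adjoint. They imply invertibility and \eqref{res}, the last bound by duality.
\end{proof}

\subsection{A gauge adapted to the photon sphere}

Let $\varphi(r)$ have compact support and equal $-\frac12\log D$ near $r=3m$. Write $\varphi_\mu=\partial_\mu\varphi$ and set
\[
(\sA^\flat\omega)_{\mu\nu}=-2\varphi_{(\mu}\omega_{\nu)},\qquad(\sB^\flat h)_\mu=2\varphi^\nu(\sG h)_{\mu\nu},\qquad L^\flat=L_{\sA^\flat,\sB^\flat},\quad P^\flat=P_{\sA^\flat}.
\]

\begin{lemma}\label{optical}
Near $r=3m$, and up to zeroth order terms, each of $L^\flat$ and $P^\flat$ is the wave operator of a connection that preserves a positive definite, stationary, spherically symmetric fibre metric.
\end{lemma}

\begin{proof}
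Define $\tilde\nabla=\nabla+C$ on $1$-forms by $(C_\mu\omega)_\nu=g_{\mu\nu}\varphi^\alpha\omega_\alpha-\varphi_\nu\omega_\mu$, and extend it to tensors. Each $C_\mu$ is antisymmetric for $g$, so $\tilde\nabla g=0$. The static unit normal $n$ satisfies $\nabla_\mu n_\nu=n_\mu\varphi_\nu$ near $r=3m$, so $\tilde\nabla n=0$. Hence $\tilde\nabla$ preserves the positive definite metric $g+2n\otimes n$.

Modulo zeroth order terms,
\begin{align*}
2(\delta^*\sB^\flat h+\sA^\flat\fb h)_{\mu\nu}&=4\varphi^\alpha\nabla_{(\mu}h_{\nu)\alpha}-4\varphi_{(\mu}(\dv h)_{\nu)}=2(C^\alpha\nabla_\alpha h)_{\mu\nu},\\
2(\fb\sA^\flat\omega)_\nu&=2\varphi^\alpha\nabla_\nu\omega_\alpha-2\varphi_\nu\dv\omega-2\varphi^\alpha\nabla_\alpha\omega_\nu=2\big((C^\alpha-\varphi^\alpha)\nabla_\alpha\omega\big)_\nu .
\end{align*}
In the first line the two terms containing $\operatorname{tr}h$ cancel. So $L^\flat$ belongs to the connection $\tilde\nabla$, and $P^\flat$ to $\tilde\nabla-d\varphi=e^\varphi\tilde\nabla e^{-\varphi}$.
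\end{proof}

Let $\Pi$ be the projection onto $\ell<\ell_0$, where $\ell_0$ will be fixed in Proposition~\ref{low}. It acts on each sphere separately. Our final choice of gauge is
\begin{equation}\label{gauge}
\sA=E\Pi+\sA^\flat(1-\Pi),\qquad\sB=\sB^\flat(1-\Pi).
\end{equation}
Since everything commutes with rotations, the \emph{model operators} are
\[
L_{\sA,\sB}=L^\sharp\Pi+L^\flat(1-\Pi),\qquad P_\sA=P^\sharp\Pi+P^\flat(1-\Pi).
\]
From now on, $L$ denotes either model operator, and $L^\sharp,L^\flat$ denote its two parts.

Patch the fibre metric of Lemma~\ref{optical} to the Euclidean one away from $r=3m$, and multiply the Cartesian components by its square root. This commutes with rotations and gives equivalent norms. In these components
\begin{equation}\label{Lform}
L=\Box+A^\mu\partial_\mu+V+W\Pi,\qquad A^\mu\in\Sy^{-2},\quad V\in\Sy^{-3},
\end{equation}
where $\Box$ is the scalar wave operator and \emph{the matrices $A^\mu$ are antisymmetric near $r=3m$}. The operator $W=L^\sharp-L^\flat$ has order one and compact spatial support, and it commutes with $\Pi$.

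We shall perturb $L$ to $L_q=L+q^{\mu\nu}\partial_\mu\partial_\nu$, with smooth real scalar coefficients satisfying
\begin{equation}\label{qcond}
|q|\le\eps\gamma\kappa,\qquad\|\partial q\|_{H^k(B)}\le\eps\gamma^2\quad\text{on every unit spacetime ball }B .
\end{equation}
Balls are always intersected with the domain. We take $k\ge5$, so that the usual product and commutator estimates hold on unit balls.

\section{Current computations}\label{s:cur}

Put $p=1-3m/r$.

\begin{lemma}[Vector field]\label{X}
There are $r_1\in(m,2m)$, a spherically symmetric vector field $X\in\Sy^0$ which is uniformly future timelike on $r\ge r_1$, and a radial function $\mu_1\in\Sy^{-1}$, such that $Q=\Lie_Xg-\mu_1g$ satisfies
\begin{equation}\label{Qpos}
Q^{\mu\nu}\partial_\mu\psi\,\partial_\nu\psi\gtrsim r^{-2}\big(|\partial_r\psi|^2+p^2|\partial\psi|^2\big)\qquad\text{on }r\ge r_1 .
\end{equation}
Near $r=3m$ we have $Q=3mr^{-2}dr^2+O(p^2)$.
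\end{lemma}

\begin{proof}
In the coordinates $(v,r)$, let $X_1=p(\partial_v+D\partial_r)$. Then
\[
\Lie_{X_1}g=pD'g+6mr^{-2}dr^2+2rp^2\slashed g .
\]
For $r<3m$ this is positive on all null vectors except the generator $\partial_v$ of the horizon. Let $\chi(r)\ge0$ be supported in $r<9m/4$ and equal $1$ near $2m$. On the generator, $\Lie_{-\chi\partial_r}g$ takes the value $D'(2m)>0$. Set
\[
X=\partial_v+\tfrac12X_1-c\chi\partial_r .
\]
By compactness, $\Lie_Xg$ is positive on all null vectors in $r\le5m/2$ if $c>0$ is small. Also $g(X,X)=-(1+\frac p2)\big(D(1-\frac p2)+2c\chi\big)$, so $X$ is uniformly timelike on $r\ge r_1$ for some $r_1<2m$.

By Finsler's lemma, a quadratic form that is positive on the null cone becomes positive definite after subtracting a suitable multiple of $g$. This gives $\mu_1$ locally in $r\le5m/2$. For $r\ge9m/4$ we can take
\[
Q=3mr^{-2}dr^2+rp^2\slashed g-\tfrac19mp^2r^{-2}g .
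\]
A radial partition of unity finishes the proof.
\end{proof}

\begin{prop}[High frequency estimate]\label{high}
Let $L$ have the form \eqref{Lform}, possibly with $W=0$. There is $k_0$ such that, for each $k\ge k_0$, there is $\eps>0$ with the following property. For every weight and every $q$ satisfying \eqref{qcond},
\begin{equation}\label{highest}
\|\gamma^{1/2}\partial u\|_k+\|r^{-1}p\,\partial u\|_k+\|r^{-2}u\|_k\lesssim\|\gamma^{-1/2}L_qu\|_k+\|1_{r\le R}\,u\|_0 .
\end{equation}
\end{prop}

\begin{proof}
Put $f=L_qu$ and $\psi=X^ku$. Let $\chi(r)$ and $\tilde\chi(r)$ be cutoffs equal to $1$ near $3m$, with $\tilde\chi=1$ on the support of $\chi$. Both are supported in the part of $(5m/2,4m)$ where the $A^\mu$ are antisymmetric. Define
\begin{align*}
\cB&=\|\gamma^{1/2}\partial u\|_k+\|r^{-1}p\,\partial u\|_k+\|r^{-1}\partial_ru\|_k,\qquad\cH=\|w\chi u\|_{H^{k+1/2}},\\
\cE&=\|\gamma^{-1/2}f\|_k+\|(\gamma^{1/2}+r^{-1})\partial u\|_{k-1}+\|r^{-2}u\|_0 .
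\end{align*}
Call a quantity \emph{acceptable} if it is bounded by $C_k(\cB\cE+\cE^2+\cH^2+\eps\cB^2)$, and write $\equiv$ for equality up to acceptable terms. Every integral
\begin{equation}\label{lot}
\int w^2a\,\partial^\alpha u\cdot\partial^\beta u,\qquad|\alpha|\le k,\quad1\le|\beta|\le k+1,
\end{equation}
is acceptable if the matrix $a$ and its derivatives are $O(\gamma+r^{-2})$, and $O(r^{-3})$ in the case $\alpha=0$. Indeed, use Cauchy--Schwarz for $(1-\chi^2)a$, and the pairing of $H^{1/2}$ with $H^{-1/2}$ for $\chi^2a$. The same holds if either $u$ is replaced by $\Pi u$.

\emph{Step 1, the commuted energy identity.}
We have $\Box X=(X+\mu_1)\Box+Q^{\mu\nu}\partial_\mu\partial_\nu+O(r^{-2})\partial$. By induction,
\begin{equation}\label{comm}
L_q\psi=(X+\mu_1)^kf+kQ^{\mu\nu}\partial_\mu\partial_\nu X^{k-1}u+E_1+E_2 .
\end{equation}
Here $E_1$ is a sum of terms $a\,\partial^\alpha u$ and $a\,\partial^\alpha\Pi u$ as in \eqref{lot}. The term $E_2=q\partial^2X^ku-(X+\mu_1)^k(q\partial^2u)$ satisfies $\|\gamma^{-1/2}E_2\|_0\lesssim\eps\cB$, by \eqref{qcond} and because $|q|/r\le\eps\gamma^2$.

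Choose $r_1<r_2<r_3<2m$. Let $\Theta$ be $w^2$ times a non-decreasing function of $r$ which vanishes near $r\le r_1$ and equals $1$ for $r\ge r_2$. Then $\nabla\Theta$ is future causal, since $\nabla r$ is future timelike in $r<2m$. Let $\mathbb T$ be the sum of the energy--momentum tensors of the components of $\psi$. We have
\[
\mathbb T(\nabla\Theta,X)\gtrsim\Theta\gamma|\partial\psi|^2 .
\]
Put $Z=\Theta(X+\mu_2)$ with $\mu_2=\frac14\operatorname{tr}\Lie_Xg-\frac12\mu_1$, and $\mathcal Q=\int\Theta\,Q^{\mu\nu}\partial_\mu\psi\cdot\partial_\nu\psi$. The divergence theorem gives
\[
-\int\Box\psi\cdot Z\psi\equiv\int\mathbb T(\nabla\Theta,X)+\tfrac12\mathcal Q .
\]
Integrating by parts first in $X$ and then in $\partial_\mu$, we also get
\[
\int Q^{\mu\nu}\partial_\mu\partial_\nu X^{k-1}u\cdot Z\psi\equiv\mathcal Q .
\]
Since $q$ is scalar, integration by parts bounds $\int q\partial^2\psi\cdot Z\psi$ by $C_k\eps\cB^2$. Pairing \eqref{comm} with $Z\psi$ therefore yields
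\begin{equation}\label{energy}
\int\mathbb T(\nabla\Theta,X)+(k+\tfrac12)\mathcal Q\equiv\int\Theta\,(A^\mu\partial_\mu\psi+W\Pi\psi)\cdot X\psi .
\end{equation}

We claim that, up to acceptable terms, the right side is at most $C\mathcal Q$ with $C$ independent of $k$. Split the integrand with $1=(1-\chi^2)+\chi^2$. For the first part the claim follows from \eqref{Qpos}. The integral $\int\Theta\chi^2A^\mu\partial_\mu\psi\cdot X\psi$ is acceptable: exchanging the two derivatives by parts turns it into its negative, because $A^\mu$ is antisymmetric.

In the remaining integral we may replace $X\psi$ by $X\Pi\psi$. Pairing \eqref{comm} with $w^2\chi^2\Pi\psi$ shows that $\int w^2\chi^2g^{\mu\nu}\partial_\mu\Pi\psi\cdot\partial_\nu\Pi\psi\equiv0$. Angular derivatives are bounded on the range of $\Pi$. Hence
\begin{equation}\label{lowl}
\|\chi\,\partial\Pi\psi\|_0^2\le C\|\chi\,\partial_r\psi\|_0^2+\text{acceptable terms},
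\end{equation}
which proves the claim. For $k\ge k_0>C$ we conclude that
\begin{equation}\label{step1}
\int_{r\ge r_2}w^2\big(\gamma|\partial\psi|^2+r^{-2}p^2|\partial\psi|^2+r^{-2}|\partial_r\psi|^2\big)\quad\text{is acceptable.}
\end{equation}

\emph{Step 2, recovering all derivatives.}
As $X$ is timelike, $\Box$ and $X^k$ have no common characteristic covector. On concentric balls $B\Subset B'$ of fixed radii in $\{r\ge r_2\}$, we therefore have the uniform elliptic estimate
\[
\|v\|_{H^k(B)}\lesssim\|X^kv\|_{L^2(B')}+\|\Box v\|_{H^{k-2}(B')}+\|v\|_{H^{k-1}(B')} .
\]
Apply it to $v=\partial u$, $p\,\partial u$ and $\partial_ru$, and sum over balls with the weights occurring in $\cB$. The equation gives $\|(\gamma^{1/2}+r^{-1})\Box u\|_{k-1}\lesssim\cE+\eps\cB$. So by \eqref{step1}, the part of $\cB^2$ in $r\ge r_3$ is acceptable.

Inside the black hole $-r$ is a time function. The standard energy estimate for this time function bounds $\|u\|_{k+1}$ on $\{r\le r_3\}$ by $\|f\|_k$ and the same norm on $\{r_3\le r\le2m\}$. Hence $\cB^2$ is acceptable, and for small $\eps$,
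\begin{equation}\label{step2}
\cB\lesssim\cE+\cH .
\end{equation}

\emph{Step 3, the photon sphere.}
We show that trapping costs less than half a derivative; sharper results for scalar waves are in \cite{MMTT}. Let $z=w\tilde\chi\psi$ and $s=r-3m$, and let $\|\cdot\|$ be the unweighted $L^2$ norm. Then $\|z\|\lesssim\cE$ and $\|\partial_rz\|+\|s\,\partial z\|\lesssim\cB+\cE$. By \eqref{comm}, \eqref{lowl} and the form of $Q$ near $3m$,
\[
\|(\Box+A^\mu\partial_\mu+q\partial^2)z\|\lesssim\cB+\cE+\cH .
\]
For small $d>0$, put $F=\tanh(s/d)$ and $Y=F\partial_r+\frac12F'$. This operator is skew-adjoint for the measure $dt\,dr\,d\omega$, which we use in this step. From $r^2\Box=-r^2D^{-1}\partial_t^2+\partial_rr^2D\partial_r+\slashed\Delta$ we get
\[
-\int r^2\Box z\cdot Yz=\int\big(r^2DF'-\tfrac12(r^2D)'F\big)|\partial_rz|^2+\tfrac12F(r^2/D)'|\partial_tz|^2-\tfrac14(r^2DF'')'|z|^2 ,
\]
and $(r^2/D)'$ is a positive multiple of $s$.

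The operator $A_0=r^2A^\mu\partial_\mu$ is symmetric up to a bounded term. So $\int A_0z\cdot Yz$ equals $\frac12\int[A_0,Y]z\cdot z$ up to $C\|z\|\|Yz\|$. In $[A_0,Y]$, every derivative other than $\partial_r$ carries a factor $F$, and $|F|\le|s|/d$. This term is thus at most $C_d\,\cE(\cB+\cE)$. The term with $q$ is at most $C_d\eps\cB^2$ after integration by parts. Since $|F|\le1$, we obtain
\begin{equation}\label{mor}
\int F'|\partial_rz|^2+sF|\partial_tz|^2\le C(\cB+\cH)^2+C_d(\cE^2+\eps\cB^2),
\end{equation}
with $C$ independent of $d$.

For a function $v(s)$ and $\sigma\in\R$,
\[
|\sigma|\int|v|^2\le Cd\int\big(F'|v'|^2+sF\sigma^2|v|^2\big)+Cd^{-2}\int|v|^2 .
\]
Indeed, on $|s|\le d$ apply the harmonic oscillator bound $-\partial_s^2+\sigma^2s^2\ge|\sigma|$ to $v$ cut off to $|s|\le2d$. On $|s|\ge d$ use $|\sigma|\le d^2\sigma^2+d^{-2}$. We apply this to the Fourier transform of $z$ in $t$.

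Finally, $\Box$ and $\partial_tX^k$ have no common characteristic covector near $r=3m$. Therefore
\[
\cH\lesssim\|\partial_tX^k(w\chi u)\|_{H^{-1/2}}+\|\Box(w\chi u)\|_{H^{k-3/2}}+\cE\lesssim\big\||\partial_t|^{1/2}z\big\|+\cE+\eps\cB .
\]
With \eqref{mor} this gives $\cH^2\le Cd(\cB+\cH)^2+C_d(\cE^2+\eps\cB^2)$. Choose $d$ small and then $\eps$ small. By \eqref{step2}, we get $\cB+\cH\lesssim\cE$.

\emph{Step 4, lower order terms.}
By interpolation,
\[
\cB+\cH+\cE\lesssim\|\gamma^{-1/2}f\|_k+\|(\gamma^{1/2}+r^{-1})\partial u\|_0+\|r^{-2}u\|_0 .
\]
Apply \eqref{led} to $u$ cut off to $r\ge R/2$, with the commutator as $f_2$. This bounds the last two terms by $\|\gamma^{-1/2}f\|_0+\eps\cB+\|1_{r\le R}(u,\partial u)\|_0$. One more interpolation in $r\le R$ proves \eqref{highest}.
\end{proof}

\section{Ansatz}\label{s:ans}

In this section we solve \eqref{eve} to infinite order.

\begin{theorem}\label{ansatz}
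For large $\lambda$ there is an adapted metric $\gapp$ with $\Ric(\gapp)\in\A^{\infty,\infty}$.
\end{theorem}

We prove it in Section~\ref{s:iter}, after solving the two model problems.

\subsection{Solvability near a black hole}

For $c=(\mu,J)\in\R^4$, where $J$ is a Killing form of the unit sphere, let
\[
\dot g_c=\frac{2\mu}r\,dv^2+\frac2rJ_A\,dv\,d\omega^A\in\Sy^{-1}.
\]
These are the linearised Kerr solutions on Schwarzschild, so $\Ric'(\dot g_c)=0$.

\begin{lemma}\label{near}
On Schwarzschild the following hold.
\begin{enumerate}
\item[a)] There is a linear map $K$, continuous from $\Sy^{\nu-1}$ to $\Sy^\nu$ for every $\nu>-2$, with $\fb K={\rm Id}$.
\item[b)] On $\{f\in\Sy^{-2/3}:\fb f=0\}$ there are continuous linear maps $f\mapsto Sf\in\Sy^{4/3}$ and $f\mapsto c(f)\in\R^4$ with $\Ric'(Sf+t\,\dot g_{c(f)})=f$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the coordinates $(v,r,\omega)$ and raise angular indices with $\slashed g$.

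a) A stationary tensor $T=T_{vv}dv^2+2T_{vA}dv\,d\omega^A+e\,r^2\slashed g$ has divergence
\begin{equation}\label{div}
\begin{gathered}
(\dv T)_r=-2e/r,\qquad(\dv T)_A=r^{-2}\partial_r(r^2T_{vA})+\sn_Ae,\\
(\dv T)_v=r^{-2}\big(\partial_r(r^2T_{vv})+\sn^AT_{vA}\big).
\end{gathered}
\end{equation}
Given the left sides, solve in turn for $e$, $T_{vA}$ and $T_{vv}$, integrating from $r=m$. Let the value of $K$ be $\sG T$. Since $\sG^2={\rm Id}$, this is a right inverse of $\fb$.

b) \emph{The part $\ell\ge2$.} Here $L^\sharp$ is the operator on $2$-tensors. Both $\hat L^\sharp(0)$ and $\hat P^\sharp(0)$ differ from the flat Laplacian by operators $\Sy^\nu\to\Sy^{\nu-3}$. Inverting the flat Laplacian twice near infinity reduces the equation $L^\sharp h=-2f$ to one with a source in $\Sy^{-8/3}$. Theorem~\ref{hhv}a) then gives a solution $h\in\Sy^{4/3}$.

The form $\Upsilon=\fb h\in\Sy^{1/3}$ satisfies $P^\sharp\Upsilon=0$, by the Bianchi identity. Thus $\Delta\Upsilon\in\Sy^{-8/3}$, and $\Upsilon$ is a constant form plus an element of $\Sy^{-2/3}$. Constant forms have $\ell\le1$, so the constant vanishes. Hence $\Upsilon=0$ by Theorem~\ref{hhv}a), and $\Ric'(h)=f$.

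\emph{The part $\ell\le1$.} We linearise the Bondi--Sachs metric \cite{BS}
\[
-e^{2\beta}\Big(D-\frac{2\mu}r\Big)dv^2+2e^{2\beta}dv\,dr+r^2\slashed g_{AB}(d\omega^A+U^Adv)(d\omega^B+U^Bdv)
\]
at $\beta=\mu=U=0$. The linearised Ricci tensor has components
\begin{gather*}
R_{rr}=\frac4r\partial_r\beta,\qquad2r^2R_{rA}=\partial_r(r^4\partial_rU_A)-2r^4\partial_r(r^{-2}\sn_A\beta),\\
\slashed g^{AB}R_{AB}=4\partial_r\mu+4\beta-2\slashed\Delta\beta+r^{-2}\partial_r(r^4\sn^AU_A).
\end{gather*}
We match these to $f$ by integrating from $r=m$. This gives $\beta=O(r^{4/3})$, $U=O(r^{1/3})$ and $\mu=O(r^{7/3})$, so the perturbation lies in $\Sy^{4/3}$.

There are no trace-free symmetric tensors on the sphere with $\ell\le1$. So the remainder $f'$ has $f'_{rr}=f'_{rA}=f'_{AB}=0$, and $\sG f'$ is a divergence-free tensor of the form in a), with $e=-f'_{vr}$. By \eqref{div}, $f'_{vr}=0$, and $f'$ is determined by the values of $f'_{vv}$ and $f'_{vA}$ at $r=m$. These range over a space of dimension $4+6$.

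Let $Y$ be a spherical harmonic of degree one. For the following perturbations, the only non-zero components of the linearised Ricci tensor are those listed:
\[
\begin{array}{l|cc}
&R_{vv}&R_{vA}\\\hline
\mu=v&2r^{-2}&0\\
\mu=r^2Y,\ U=\sn Y&6mYr^{-2}&0\\
\mu=Y&2Yr^{-3}&-r^{-2}\sn_AY\\
U=vr^{-3}J&0&\frac32r^{-2}J_A
\end{array}
\]
The first is the linearised Vaidya metric and the second is Kinnersley's photon rocket \cite{Ki}. The four rows span all ten dimensions. The second and third perturbations lie in $\Sy^1$. The first and fourth have the form $v\dot g_c=t\dot g_c+F_0\dot g_c$, and $F_0\dot g_c\in\Sy^0$.
\end{proof}

\subsection{Solvability in the far region}

In the next lemma, the bounds defining $\A^{a,b}$ are imposed on all of $\Omega$ minus the lines.

\begin{lemma}\label{mink}
Let $a>0$ and $\nu\in\{1/3,5/3\}$. Let $f\in\A^{a+2,a+\nu}$ be smooth on $\Omega$. The retarded solution of $\Box_\eta u=f$ satisfies
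\[
u-\sum_j\chi_jp_j\in\A^{a,a+\nu},\qquad p_j=\sum_{|\alpha|<\nu}p_{j\alpha}(t_j)\,y_j^\alpha,
\]
where $p_{j\alpha}$ is a symbol of order $-a-|\alpha|$.
\end{lemma}

\begin{proof}
Let $u_1=\sum_j\chi_j\Delta_{y_j}^{-1}(\chi_jf)$, with the inverse from Section~\ref{s:spaces} and with $t_j$ as a parameter. Then $u_1\in\A^{a,a+\nu}$ and $f_1=f-\Box_\eta u_1\in\A^{a+2,a+\nu+2}$. Since $\nu>0$, no distribution supported on the lines appears. After $l$ such steps the remainder satisfies $|\partial^\alpha f_l|\lesssim\rho^{-a-2-|\alpha|}$ for $|\alpha|\le2l-2$.

The support of each $u_i$ meets every past light cone in a compact set, so $u_i$ is the retarded solution for the source $\Box_\eta u_i$. Hence
\[
u-\sum_{i\le l}u_i=-\frac1{4\pi}\int f_l(t-|x'|,x-x')\,\frac{dx'}{|x'|}.
\]
At the argument of $f_l$, the function $\rho$ is bounded below by a multiple of $\rho(t,x)+|x'|$. So the derivatives of the right side are $O(\rho^{-a-|\alpha|})$ for $|\alpha|\le2l-2$. Let $p_j$ be its Taylor polynomial of degree $<\nu$ at $y_j=0$. This does not depend on $l$, and $l$ is arbitrary.
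\end{proof}

\subsection{Iteration scheme}\label{s:iter}

Let $g$ and $g+h$ be adapted, with $h\in\A^{a,b}$. Integrating $\Ric'_{g+sh}(h)$ over $s\in[0,1]$ and using \eqref{adapted}, we find
\begin{align}
\Ric(g+h)-\Ric(g)-\Ric'_\eta(h)&\in\A^{a+5/2,b},\label{e1}\\
\Ric(g+h)-\Ric(g)-\Ric'_{g_j}(h)&\in\A^{a+3,b+2}\quad\text{in }\cC_j .\label{e2}
\end{align}
Similarly, if $\Ric(g)\in\A^{a,b}$, the Bianchi identity gives
\begin{equation}\label{e3}
\fb_\eta\Ric(g)\in\A^{a+3/2,b},\qquad\fb_{g_j}\Ric(g)\in\A^{a+2,b+2}\ \text{ in }\cC_j .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{ansatz}]
For $b=3,\frac{10}3,\frac{11}3,\dots$ we construct an adapted metric with
\begin{equation}\label{ind}
\Ric(g)\in\A^{b+2/3,b}.
\end{equation}

\emph{Step 0.} We show that $\glin$ satisfies \eqref{ind} with $b=3$. We have $\Ric'_\eta(e_i)=O(r_i^{-4})$ and $\Ric'_\eta(\Lie_\xi\eta)=0$. Away from the holes, this gives $\Ric(\glin)=O(\rho^{-4}\log^2\rho)$. In $\cC_j$ we have $\glin=g_j+e$, where $e\in\A^{1,3}$ by Lemma~\ref{fermi} and $\Ric'_\eta(e)\in\A^{4,4}$. Since $\Ric(g_j)=0$ and $e_j\in\A^{1,0}$, it follows that $\Ric(\glin)\in\A^{4,3}$ there.

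\emph{Step 1, improvement near the holes.} Assume \eqref{ind}. Regard $f=\chi_j\Ric(g)$ as a symbol of order $-b$ in $t_j$ with values in $\Sy^{-2/3}$. Let $\fb_0$ be $\fb_{g_j}$ with the $\partial_{t_j}$ term omitted. By \eqref{e3}, $\fb_0f\in\A^{b+5/3,b+1}$, and it is supported in $\cC_j$. By Lemma~\ref{near}a), $K\fb_0f$ is then both a symbol of order $-b$ with values in $\Sy^{-2/3}$ and a symbol of order $-b-1$ with values in $\Sy^{1/3}$. In particular, $\chi_jK\fb_0f\in\A^{b+2/3,b+1}$.

Apply Lemma~\ref{near}b) to $f'=f-K\fb_0f$ for each $t_j$, and set
\[
h_j=-\chi_j\big(Sf'+\dot g_{C(t_j)}\big),\qquad C(t_j)=\int_{-\infty}^{t_j}c(f')\,dt_j' .
\]
The two terms lie in $\A^{b-4/3,b}$ and $\A^{b,b-1}$. Hence $h_j\in\A^{b-4/3,b-1}\subset\A^{5/3,2}$. The tensor $\Ric'_{g_j}(h_j)+\chi_jf'$ consists of terms with a derivative of $\chi_j$, a time derivative of $Sf'$, or $C''$. All of them lie in $\A^{b+2/3,b+1}$. By \eqref{e2},
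\[
\Ric\Big(g+\sum_jh_j\Big)\in\A^{b+2/3,b+1}.
\]

\emph{Step 2, improvement far from the holes.} Call this new metric $g$, and put $a=b-4/3$. Then $\Ric(g)\in\A^{a+2,a+5/3}$. Let $f$ be $\Ric(g)$ times a cutoff which vanishes where some $r_j\le2m_j$ and equals $1$ where all $r_j\ge3m_j$. Extend $f$ by zero to $\Omega$. We have $\Ric(g)-f\in\A^{\infty,a+5/3}$, and $\fb_\eta f\in\A^{a+10/3,a+5/3}$ by \eqref{e3}.

Let $u$ be the retarded solution of $\Box_\eta u=2f$. Then
\[
\Ric'_\eta(u)=-f+\delta^*_\eta\Upsilon,
\]
where $\Upsilon=\fb_\eta u$ is the retarded solution of $\Box_\eta\Upsilon=2\fb_\eta f$. Lemma~\ref{mink}, with $\nu=1/3$ and with $a+4/3$ in place of $a$, gives $\delta_\eta^*\Upsilon\in\A^{a+7/3,a+5/3}$. Next apply Lemma~\ref{mink} to $u$ with $\nu=5/3$, and Lemma~\ref{fermi} to the resulting polynomials $p_j$. We obtain
\[
h=u+\sum_j\Lie_{\xi_j[p_j]}\eta\in\A^{a,a+5/3},\qquad\Ric'_\eta(h)=\Ric'_\eta(u).
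\]
By \eqref{e1}, $\Ric(g+h)\in\A^{a+7/3,a+5/3}$. This is \eqref{ind} for $b+1/3$.

\emph{Step 3, summation.} The corrections made at stage $b$ lie in $\A^{b-4/3,b-1}$. As we go, we multiply them by a cutoff to $\rho\ge R_b$. This changes them by elements of $\A^{\infty,\infty}$, so the induction is unaffected. If the $R_b$ grow fast enough, independently of $\lambda$, then all the metrics stay uniformly non-degenerate and the corrections from stage $b$ onwards have a sum in $\A^{b-4/3,b-1}$. The limit is the required metric $\gapp$.
\end{proof}

\section{Linear estimates}\label{s:lin}

We now remove the last term of \eqref{highest}. We first treat the stationary operator, allowing a loss of derivatives.

\begin{prop}\label{low}
Fix $\ell_0$ large. There is $s_0$ such that both model operators satisfy, for every regular weight,
\begin{equation}\label{lowest}
\|\gamma^2u\|_0+\|\gamma\partial_tu\|_0+\|\gamma\partial_t^2u\|_0+\|\gamma^{1/2}1_{r\le R}\,\partial_t^2u\|_0\lesssim\|Lu\|_{s_0}.
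\end{equation}
\end{prop}

\begin{proof}
We first prove \eqref{lowest} for $w=e^{-\gamma t}$, uniformly in $0<\gamma\le C_0$, when $u$ is the forward solution for a source $f\in C_c^\infty$. We may treat $(1-\Pi)u$ and $\Pi u$ separately.

\emph{Step 1, large angular momenta.} On $\ker\Pi$ we have $L=L^\flat$. Fix $\bar\gamma$ larger than the exponential growth rate of $H^{k_0+2}$ norms for $L^\flat$, where $k_0$ is given by Proposition~\ref{high} for $L^\flat$. For $\gamma\ge\bar\gamma$ the claim is the standard energy estimate.

For $\gamma<\bar\gamma$, take a weight that equals $e^{-\gamma t}$ up to a time $T$ and whose rate then increases to $\bar\gamma$. This can be done with uniform constants $C_i$, by letting the inverse of the rate decrease linearly, with rounded corners. Apply \eqref{highest} to $L^\flat$ with $q=0$ and $k=k_0$. The constant does not involve $\ell_0$. On $\ker\Pi$,
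\[
\|1_{r\le R}\,u\|_0\le C\ell_0^{-1}\|r^{-2}u\|_1 ,
\]
so the last term of \eqref{highest} is absorbed if $\ell_0$ is large. This fixes $\ell_0$. Letting $T\to\infty$, we get $\gamma\|\partial u\|_{k_0}+\gamma^{1/2}\|r^{-2}u\|_{k_0}\lesssim\|f\|_{k_0}$. With \eqref{hardy} this gives \eqref{lowest}.

\emph{Step 2, small angular momenta.} Here $L=L^\sharp$. In this step all norms are spatial, $\|\cdot\|$ is the $L^2$ norm, and $\gamma=\Imm\sigma$. Given $\|f\|_{H^s}=1$, we construct an $H^2$ solution of $\hat L(\sigma)u=f$, linear in $f$ and holomorphic in $\sigma$, with
\begin{equation}\label{freq}
\gamma|\sigma|\,\|u\|+\gamma^{1/2}|\sigma|^2\|1_{r\le R}\,u\|\lesssim\langle\sigma\rangle^{s'}
\end{equation}
for some $s'$. For large $\Imm\sigma$, the energy estimate shows that $H^2$ solutions are unique, so this construction gives the Fourier transform of the forward solution. Shifting the contour and applying Plancherel's theorem then gives \eqref{lowest}.

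Let $\chi(r)$ vanish for $r\le R/2$ and equal $1$ for $r\ge R$. Let $\chi_1$ vanish for $r\le R/4$ and equal $1$ for $r\ge R/2$. The commutator $C=[\hat L(\sigma),\chi]$ has order one and compact support, and it does not depend on $\sigma$. Set
\[
u_1=\tilde\sR(\chi_1f),\qquad F=(1-\chi)f-Cu_1,\qquad v=\sR F,\qquad u=\chi u_1+v .
\]
Then $\hat L(\sigma)u=f$, and
\begin{equation}\label{out}
\chi v=\tilde\sR(\chi F+Cv).
\end{equation}
By \eqref{res}, $\chi u_1$ satisfies \eqref{freq}. By \eqref{res} and elliptic regularity, $\|F\|_{H^s}\lesssim\langle\sigma\rangle^{s+2}\gamma^{-1/2}$, and $F$ is supported in $r\le R$. For $|\sigma|\ge1$, the bound \eqref{freq} for $v$ follows from Theorem~\ref{hhv}b), \eqref{out} and \eqref{res}.

Now let $|\sigma|\le1$. To handle the double pole we use the decay of the zero modes. Let $\phi$ be one of the $\phi_i$. Let $\phi_\sigma$ be $\phi$ times a cutoff in $|\sigma|r$ which equals $1$ for $|\sigma|r\le R$. On the support of $\chi$, the operator $\hat L(\sigma)-\hat L(0)$ is multiplication by $O(|\sigma|r^{-2}+|\sigma|^2)$. Hence
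\[
|\chi\hat L(\sigma)\phi_\sigma|\lesssim r^{-7/4}\big(|\sigma|r^{-2}+|\sigma|^2\big)1_{|\sigma|r\lesssim1},\qquad\text{so}\qquad\|r^{7/4}\chi\hat L(\sigma)\phi_\sigma\|\lesssim|\sigma|^{1/2}.
\]
Also $\|\chi\phi_\sigma\|\lesssim1$. The same bounds hold for $\phi^*_\sigma$ and $\hat L(\sigma)^*$. We have
\[
\tilde\sR C\phi=\chi\phi_\sigma-\tilde\sR\chi\hat L(\sigma)\phi_\sigma,\qquad\langle Cu_1,\phi^*\rangle=\langle\chi u_1,\hat L(\sigma)^*\phi^*_\sigma\rangle-\langle\chi f,\phi_\sigma^*\rangle .
\]
Since $\gamma\le|\sigma|$, the estimate \eqref{res} now gives
\[
\|\tilde\sR C\phi_i\|+|\langle F,\phi_i^*\rangle|\lesssim(|\sigma|/\gamma)^{1/2}.
\]
By \eqref{pole}, $v=\sigma^{-2}\sum_i\langle F,\phi_i^*\rangle\phi_i+O(|\sigma|^{-1}\gamma^{-1/2})$ in $H^2(r\le R)$. Thus $\|1_{r\le R}\,v\|\lesssim|\sigma|^{-3/2}\gamma^{-1/2}$. Inserting the expansion into \eqref{out}, we get
\[
\|\chi v\|\lesssim|\sigma|^{-2}\cdot\frac{|\sigma|}\gamma+\gamma^{-1/2}\cdot|\sigma|^{-1}\gamma^{-1/2}\lesssim\frac1{|\sigma|\gamma}.
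\]
This proves \eqref{freq}.

\emph{Step 3, regular weights.} Define times $T_i$, $i\in\mathbb Z$, by $w(T_i)=e^{-i}$, and put $\gamma_i=\gamma(T_i)$. The function $\gamma$ is non-decreasing and $\gamma w^{1/8}$ is non-increasing. So $\gamma_{i+1}\sim\gamma_i$ and $T_{i+1}-T_i\sim1/\gamma_i\gtrsim1$. Write $Lu=\sum f_i$, using a partition of unity subordinate to the intervals $[T_i,T_{i+2}]$. Let $u_i$ be the forward solution for $f_i$; it vanishes for $t\le T_i$.

For $0\le c\le2$, $l\ge i$ and $t\in[T_l,T_{l+1}]$,
\[
w\gamma^c=w^{1/4}\cdot w^{1/4}\gamma^c\cdot w^{1/2}\le e^{-(l-i)/4}\,w(T_i)\,\gamma_i^c\,e^{-\gamma_i(t-T_i)/2}.
\]
Apply the estimate with the constant rate $\gamma_i/2$. It shows that the left side of \eqref{lowest} for $u_i$, restricted to $[T_l,T_{l+1}]$, is at most $Ce^{-(l-i)/4}\|f_i\|_{s_0}$. Young's inequality for sequences completes the proof.
\end{proof}

\begin{prop}[Estimate for one black hole]\label{one}
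There is $k_1$ such that, for each $k\ge k_1$, there is $\eps>0$ with the following property. For both model operators, every regular weight and every $q$ satisfying \eqref{qcond},
\begin{equation}\label{oneest}
\|\gamma^2u\|_{k+1}+\|\gamma\kappa\,\partial u\|_k\lesssim\|L_qu\|_k .
\end{equation}
\end{prop}

\begin{proof}
Take $k_1\ge\max(k_0+2,s_0+1,7)$. Let $\cX$ be the left side of \eqref{oneest}, and put $\mathcal Y=\|L_qu\|_k+\eps\cX$. It suffices to show that $\cX\lesssim\mathcal Y$.

By \eqref{qcond}, $\|q\partial^2u\|_{k-1}\lesssim\eps\cX$, so $\|Lu\|_{k-1}\lesssim\mathcal Y$. Hence the left side of \eqref{lowest} is $O(\mathcal Y)$.

Next, $\|[q\partial^2,\partial_t^2]u\|_{k-2}\lesssim\eps\|\gamma^2u\|_{k+1}$. Apply \eqref{highest} to $\partial_t^2u$, at order $k-2$ and with the weight $w\gamma^{1/2}$. The last term is controlled by \eqref{lowest}, and we obtain
\begin{equation}\label{tt}
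\|\gamma\partial_t^2u\|_{k-1}\lesssim\mathcal Y .
\end{equation}
Apply \eqref{highest} also to $u$, with the weight $w\gamma^2$. Since $\kappa\sim\gamma$ for bounded $r$, this bounds the part of $\cX$ in $r\le11m/4$ by $C\mathcal Y$.

On $r\ge9m/4$ we use the uniformly elliptic spacetime equation
\[
(\Box+2D^{-1}\partial_t^2)u=Lu+2D^{-1}\partial_t^2u-(A^\mu\partial_\mu+V+W\Pi)u .
\]
Let $\chi(r)$ be supported in this region and equal $1$ for $r\ge5m/2$. Pair the equation with $(w\gamma\kappa\chi)^2u$, and integrate by parts on the left side and in the term $\partial_t^2u$. Using $|\partial(w\gamma\kappa\chi)|\lesssim w\gamma^2$ and $\kappa/r\le\gamma$, we find
\[
\|\gamma\kappa\chi\,\partial u\|_0\lesssim\|Lu\|_0+\|\gamma\partial_tu\|_0+\|\gamma^2u\|_1\lesssim\mathcal Y+\|\gamma^2u\|_1 .
\]
By \eqref{tt}, the right side of the equation, multiplied by $\gamma\kappa$, has $\|\cdot\|_{k-1}$ norm at most $C(\mathcal Y+\|\gamma^2u\|_k)$. Apply interior elliptic regularity on balls of fixed radius to $u$ minus its mean, and sum over the balls. This gives $\|\gamma\kappa\,\partial u\|_k\lesssim\mathcal Y+\|\gamma^2u\|_k$.

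As $\gamma\lesssim\kappa$, we conclude that $\cX\lesssim\mathcal Y+\|\gamma^2u\|_k$. The last term is removed by interpolating between $\|\gamma^2u\|_{k+1}\le\cX$ and $\|\gamma^2u\|_0\lesssim\mathcal Y$.
\end{proof}

\section{Multi-black hole scattering}\label{s:multi}

\subsection{The gauge-fixed equation}

On $\M$, let $\sA$ and $\sB$ be the sums over $j$ of the operators \eqref{gauge} for the metrics $g_j$. They are supported where some $r_j$ is bounded, and they act on spheres contained in the level sets of $\tau$. Let $\bar\nabla$ be the connection of $\gapp$. Following DeTurck \cite{DT}, for $g=\gapp+h$ we set
\[
\Upsilon_\mu=g^{\alpha\beta}\big(\bar\nabla_\alpha h_{\beta\mu}-\tfrac12\bar\nabla_\mu h_{\alpha\beta}\big)+(\sB h)_\mu,\qquad\mathcal F(h)=-2\Ric(g)+2(\delta_g^*+\sA)\Upsilon .
\]
Then
\begin{equation}\label{Fexp}
\mathcal F(h)=-2\Ric(\gapp)+\mathcal F'(0)h+(g^{\mu\nu}-\gapp^{\mu\nu})\partial_\mu\partial_\nu h+\mathcal N(h).
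\end{equation}
Here $\mathcal N$ is a smooth expression, at least quadratic, in $h$, $\partial h$ and projections of such terms. Its coefficients are bounded with all derivatives.

\subsection{Linear estimate}

Write $\M_{\tau_1}=\M\cap\{\tau\le\tau_1\}$. We now use the norms $\|\cdot\|_k$ on $\M_{\tau_1}$, with
\[
w=|\tau|^N,\qquad\gamma=N/|\tau|,\qquad\kappa=\gamma r/(1+\gamma r).
\]

\begin{prop}\label{global}
Let $\mathbf L$ be either $\mathcal F'(0)$, or $2\fb_g(\delta_g^*+\sA)$ for an adapted metric $g$. Let $k\ge k_1$. For every $N\ge N(k)$ there is $\Lambda=\Lambda(k,N)$ with the following property. Suppose that $\tau_1\le-\max(\lambda,\Lambda)$, and that $q$ is smooth on $\M_{\tau_1}$ with $\|q\|_{H^{k+1}(B)}\le|\tau|^{-2}$ on unit balls. Then
\[
\|\gamma^2u\|_{k+1}\le C_k\|(\mathbf L+q^{\mu\nu}\partial_\mu\partial_\nu)u\|_k
\]
for all $u\in C_c^\infty(\M_{\tau_1})$. Here $u$ need not vanish at $\tau=\tau_1$, and $C_k$ does not depend on $N$.
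\end{prop}

\begin{proof}
Write $\mathbf L_q=\mathbf L+q\partial^2$ and $\cX(u)=\|\gamma^2u\|_{k+1}+\|\gamma\kappa\,\partial u\|_k$. Let $\chi_0=1-\sum_j\chi_j$. Constants in this proof do not depend on $N$. We first show that, for large $N$,
\begin{equation}\label{piece}
\cX(\chi_ju)\lesssim\|\mathbf L_q(\chi_ju)\|_k,\qquad j=0,\dots,n .
\end{equation}

\emph{Near a black hole.} In $\cC_j$, the weight $w$ is a constant multiple of $|t_j|^N$. Its rate $N/|t_j|$ is comparable to $\gamma$, and is small if $\Lambda\gg N$. Continue the weight as $|t_j|^N$ until the rate reaches a large constant, and keep the rate constant afterwards, rounding the corner. For $N\ge8$ this gives a regular weight, with constants $C_i$ independent of $N$.

By \eqref{adapted}, in $\cC_j$ we have $\mathbf L_q=L+\tilde q\,\partial^2+L_1$. Here $L$ is the model operator of $g_j$, and the lower order operator $L_1$ satisfies
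\[
\|L_1v\|_k\lesssim\|\tau^{-2}v\|_{k+1}\lesssim N^{-2}\cX(v).
\]
Moreover $|\tilde q|\lesssim r_j\tau^{-2}$ and $\|\partial\tilde q\|_{H^k(B)}\lesssim\tau^{-2}$. These bounds persist if we cut $\tilde q$ off between $s_j=\delta$ and $s_j=2\delta$. Since $\gamma\kappa\gtrsim Nr_j\tau^{-2}$ in $\cC_j$, condition \eqref{qcond} holds with $\eps=C/N$.

Extend $\tilde q$ and the source $(L+\tilde q\partial^2)(\chi_ju)$ past the final time by Seeley's reflection. Cut off the source on the time scale $1$, and $\tilde q$ on the time scale $1/\gamma$. This preserves \eqref{qcond} and the norm of the source, up to constants. The forward solution of the extended problem agrees with $\chi_ju$ for $\tau\le\tau_1$. Proposition~\ref{one} applies to it, and after absorbing $L_1$ we obtain \eqref{piece}.

\emph{Away from the black holes.} On the support of $\chi_0$ we have $\kappa\sim1$, and $\partial_t$ and $d\tau$ are uniformly timelike. The derivatives of the principal coefficients and the first order coefficients are $O(|\tau|^{-3/2})$. The zeroth order coefficients are $O(|\tau|^{-5/2})$. Put $v=\chi_0u$, commute with $\partial^\alpha$ for $|\alpha|\le k$, and use the multiplier $w^2\gamma\,\partial_t\partial^\alpha v$. The boundary term at $\tau_1$ has a good sign, and we get
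\[
\|\gamma\,\partial v\|_k\lesssim\|\mathbf L_qv\|_k+N^{-1}\cX(v).
\]
Since $\partial_t\tau\sim1$, Hardy's inequality gives $\|\gamma^2v\|_0\lesssim\|\gamma\partial_tv\|_0$. This proves \eqref{piece} for $j=0$.

\emph{Summation.} The commutator $[\mathbf L_q,\chi_j]$ has the form $O(|\tau|^{-1})\partial+O(\tau^{-2})$, and it is supported where $\kappa\sim1$. Hence $\|[\mathbf L_q,\chi_j]u\|_k\lesssim N^{-1}\cX(u)$. Summing \eqref{piece} gives $\cX(u)\lesssim\|\mathbf L_qu\|_k+N^{-1}\cX(u)$, and we take $N$ large.
\end{proof}

\subsection{Scattering}

\begin{proof}[Proof of Theorem~\ref{main}]
\emph{Step 1, truncated problems.} Let $\chi$ be a compactly supported cutoff equal to $1$ near $0$. For $l\ge\lambda$, consider
\begin{equation}\label{trunc}
\mathcal F(h_l)=-2\big(1-\chi(\rho/l)\big)\Ric(\gapp),\qquad h_l=0\ \text{ for }\tau\ll-l .
\end{equation}
By \eqref{Fexp}, this is a quasilinear wave system with scalar principal part and the compactly supported source $2\chi(\rho/l)\Ric(\gapp)$. The projections occur only in lower order terms, and they are bounded on the Sobolev and $C^k$ spaces of each slice. The boundaries $r_j=m_j$ are spacelike future boundaries. The usual energy method therefore gives a smooth solution, which continues as long as it stays small in $C^2$. Outside the supports of $\sA$ and $\sB$ the speed of propagation is finite, so the solution has compact support in each $\M_{\tau_1}$.

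Fix $k=k_1$ and $N=\max(N(k),8)$. Suppose that $\|\gamma^2h_l\|_{k+1}\le1$ on $\M_{\tau_1}$. Then $\|h_l\|_{H^{k+1}(B)}\lesssim|\tau|^{-6}$ on unit balls. For large $\lambda$, Proposition~\ref{global} thus applies with $q=(\gapp+h_l)^{-1}-\gapp^{-1}$, and $\|\mathcal N(h_l)\|_k\lesssim\|\tau^{-6}h_l\|_{k+1}\lesssim\lambda^{-1}$. By Theorem~\ref{ansatz}, the source has norm at most $C_{k,N}\lambda^{-1}$. Hence
\[
\|\gamma^2h_l\|_{k+1}\le C_{k,N}\lambda^{-1}\le\tfrac12\qquad\text{for }\lambda\ge\lambda_0 .
\]
By continuity in $\tau_1$, the solution $h_l$ exists on all of $\M$ and satisfies this bound, uniformly in $l$.

\emph{Step 2, the limit.} For any larger $k$ and any $N\ge\max(N(k),8)$, the same argument gives $\|\gamma^2h_l\|_{k+1}\le1$ on $\M\cap\{\tau\le-\lambda_{k,N}\}$, for some $\lambda_{k,N}$. The remaining time interval has length at most $\lambda_{k,N}$. On it, the $C^2$ bound from Step~1 and the standard higher order energy estimates bound $h_l$ in $H^{k+1}$. So $\|h_l\|_k\le C_{k,N}$ for all $k$ and $N$, uniformly in $l$ and $\lambda$. A subsequence converges in $C^\infty_{\rm loc}$ to a solution $h_\infty$ of $\mathcal F(h_\infty)=0$ with the same bounds.

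Thus $h_\infty=O(|\tau|^{-\infty})$ with all derivatives. To get decay in $x$, consider a point $(t_0,x_0)$ with $|x_0|=\rho_0\gg|t_0|$. For a small constant $c=c(\theta)$, the region
\[
\{-c\rho_0\le t\le t_0,\ |x-x_0|\le1+2(t_0-t)\}
\]
avoids the cones around the lines, and $\rho\sim\rho_0$ in it. The data at $t=-c\rho_0$ and the source are $O(\rho_0^{-\infty})$. Regard the equation there as linear in $h_\infty$. Its first order coefficients and the derivatives of its principal coefficients are $O(|t|^{-3/2})$, and its zeroth order coefficients are $O(\rho_0^{-5/2})$. By Gr\"onwall's inequality, $\|\partial h_\infty\|_{L^2}+\rho_0^{-1}\|h_\infty\|_{L^2}$ remains $O(\rho_0^{-\infty})$ on the slices of this region. Interpolating with the uniform $C^k$ bounds gives $h_\infty\in\A^{\infty,\infty}$. So $g=\gapp+h_\infty$ is adapted, with uniform constants. This is \eqref{form}.

\emph{Step 3, the gauge condition.} We have $\Ric(g)=(\delta_g^*+\sA)\Upsilon$. The Bianchi identity gives
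\[
2\fb_g(\delta_g^*+\sA)\Upsilon=0,\qquad\Upsilon\in\A^{\infty,\infty}.
\]
After increasing $\lambda_0$, Proposition~\ref{global} holds for this operator on all of $\M$, with $q=0$. Apply it to $\chi(\rho/l)\Upsilon$ and let $l\to\infty$. The right side tends to zero, so $\Upsilon=0$. Hence $\Ric(g)=0$.

\emph{Step 4, the geometric properties.} The first claim in i) is \eqref{adapted}. The spheres $r_j=3m_j/2$ are future trapped for $g_j$, and this condition is open in $C^1$. For ii), recall that $d\tau$ is timelike. For $|x|\gg|t|$ we have $\tau=t$ and $\xi=0$, and there $g-\eta$ is a symbol of order $-1$.

For iii), note that $\Lie_\xi\eta$ has vanishing linearised curvature. The other terms of $g-\eta$ lie in $\A^{1,0}$. The nonlinear terms in the curvature lie in $\A^{3,0}$, because $g-\eta\in\A^{1/2,0}$. So the curvature lies in $\A^{3,0}$, which means that it is $O(r^{-3})$.
\end{proof}

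\end{document}
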